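\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Bt}{\widetilde B}
\newcommand{\Ku}{\operatorname{Ku}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
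\newcommand{\ext}{\operatorname{ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Stab}{\operatorname{Stab}^{\dagger}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\id}{\operatorname{id}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.6em}
\numberwithin{equation}{section}
\title[Irreducibility of moduli spaces on two Fano threefolds]{Irreducibility of Bridgeland Moduli Spaces on Quartic Double Solids and Gushel--Mukai Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study moduli spaces of semistable objects in the Kuznetsov component of a smooth quartic double solid or Gushel--Mukai threefold. They are normal and irreducible for every nonzero numerical class, primitive or not, with exactly eight exceptions on a quartic double solid and four on a Gushel--Mukai threefold. No generality is assumed on the threefold.

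The canonical class is numerically twice the pullback of the theta divisor of the intermediate Jacobian. For nonexceptional primitive classes, the general Abel--Jacobi fibers therefore have Kodaira dimension zero. We also deduce that Ulrich bundles of a given rank at least three on a quartic double solid form at most one irreducible family. The proof degenerates the K3 cover of the Kuznetsov component to a ten-nodal K3 surface, where its involution differs from an Enriques involution by spherical twists.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
A single point can add a component to a moduli space on a Fano threefold. On the quintic del Pezzo threefold, Fu \cite{Fu} finds a thirteenfold of point-corrected objects beside the tenfold of rational quintics. Altavilla--Petkovi\'c--Rota \cite{APR} find a point component beside a component of root sheaves on threefolds of index two. On a quartic double solid, their second component survives in the Kuznetsov component. It is natural to ask how often such components occur as the class grows. We show that, in the Kuznetsov component of a quartic double solid or a Gushel--Mukai threefold, they never occur in dimension greater than five.

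For del Pezzo threefolds of degrees four and five, the Kuznetsov component is the derived category of a curve or a quiver, and irreducibility is classical. Li--Lin--Pertusi--Zhao \cite{LLPZ} proved it in degree three. For the two families considered here, Perry--Pertusi--Zhao \cite{PPZ2} proved nonemptiness, together with smoothness for general threefolds and suitable primitive classes. They posed the problem of determining the singularities, the number of irreducible components, and the map to the intermediate Jacobian. The Kodaira dimension of the fibers of that map is \cite[Question~8.11]{LLPZ}.

\smallskip\noindent\textbf{The moduli spaces.}
Work over $\CC$. Let $X$ be a smooth quartic double solid or a smooth Gushel--Mukai (GM) threefold. Let $\sigma$ be a Serre-invariant stability condition on $\Ku(X)$; it is unique up to the action of $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$. In every category we write $(u,v)=-\chi(u,v)$ and $v^2=(v,v)$. The numerical Grothendieck group of $\Ku(X)$ is then the Euclidean lattice $\ZZ^2$. For $v\ne0$, let $\fM(v)$ be the semistable stack and $M(v)$ its proper good moduli space. Call $v$ \emph{exceptional} if
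\[
v^2=4,\qquad\text{or}\qquad v^2=2\ \text{ and $X$ is a quartic double solid}.
\]

\begin{mainresult}\label{thm:A}
Let $v$ be any nonzero class.
\begin{enumerate}
\item The stack $\fM(v)$ is a reduced local complete intersection of pure dimension $v^2$, in which stable objects are dense.
\item If $v$ is not exceptional, then $M(v)$ is normal and irreducible of dimension $v^2+1$.
\item If $v$ is exceptional, then $M(v)$ is singular along a divisor.
\end{enumerate}
\end{mainresult}

\smallskip\noindent\textbf{The Abel--Jacobi map.}
The second Chern class defines a morphism $\AJ$ from a normal $M(v)$ to the ten-dimensional intermediate Jacobian $(J(X),\Theta)$, well defined up to translation.

\begin{mainresult}\label{thm:B}
Suppose that $v$ is not exceptional.
\begin{enumerate}
\item The canonical divisor of $M(v)$ is Cartier, and $K_{M(v)}\equiv2\AJ^*\Theta$.
\item If $v$ is primitive, then $M(v)$ has canonical singularities. Every component of a general fiber of $M(v)\to\AJ(M(v))$ has Kodaira dimension zero.
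\item If $X$ is a very general GM threefold, $v$ is primitive, and $v^2>17$, then $\AJ$ is surjective.
\end{enumerate}
\end{mainresult}

\smallskip\noindent\textbf{Ulrich bundles.}
A bundle on a quartic double solid is Ulrich if its direct image on $\PP^3$ is trivial. If $f$ is the branch equation, Ulrich bundles of rank $r$ correspond to conjugacy classes of $2r\times2r$ matrices $A$ of linear forms with $A^2=f\cdot\id$. They exist for all $r\ge2$ when $f$ is general \cite{Vacca}.

\begin{mainresult}\label{thm:C}
On any smooth quartic double solid, the stack of Ulrich bundles of rank $r\ge3$, if nonempty, is normal and irreducible of dimension $r^2$.
\end{mainresult}

\smallskip\noindent\textbf{Proof of the main results.}
The Serre functor of $\Ku(X)$ is $\tau[2]$ for an involution $\tau$. Section~\ref{sec:local} bounds the obstructed locus and reduces Theorem~\ref{thm:A}(ii) to connectedness for one threefold in each family. Section~\ref{sec:canonical} computes the canonical class and treats the smallest classes. Mukai's connectedness argument, which is used for cubic threefolds, does not suffice here: in odd dimension the contributions of $E$ and $\tau E$ to the relevant Chern class cancel.

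Instead, Sections~\ref{sec:nodal}--\ref{sec:family} degenerate the K3 cover of $\Ku(X)$ until ten spherical objects have central charge zero. On their orthogonal, the limiting involution is an Enriques involution. Section~\ref{sec:limit} shows that no component is lost in this limit, because every component gives a Lagrangian subvariety. On the Enriques surface we use Yoshioka's irreducibility theorem \cite{Yoshioka}, which Section~\ref{sec:enriques} extends to the nonprimitive classes that we need. It follows that every component of $M(v)$ contains an object built from smaller classes, and Section~\ref{sec:proofs} concludes by induction.

Several ingredients have predecessors. Ingalls--Kuznetsov \cite{IK} related ten-nodal double solids to Enriques surfaces. Bayer--Perry \cite{BP} deformed K3 covers together with their involutions. Flapan--Macr\`i--O'Grady--Sacc\`a \cite{FMOS} and Rizzo \cite{Rizzo} studied fixed loci through singular degenerations. The extension loci in our induction come from \cite{LLPZ}.

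\section{Enriques categories and the singular locus}\label{sec:local}
This section proves Theorem~\ref{thm:A}(i), (iii), and the normality assertion in (ii).

Let $\cC$ be either $\Ku(X)$ or the derived category of an Enriques surface $Y$. In the second case $\tau=-\otimes K_Y$ and $\sigma\in\Stab(Y)$. The $\tau$-equivariant category $\cD$ is a K3 category with an involution $\rho$. There are functors $\pi^*:\cC\to\cD$ and $\pi_*:\cD\to\cC$ with
\[
\pi_*\pi^*=\id\oplus\tau,\qquad \pi^*\pi_*=\id\oplus\rho,\qquad(\pi^*v)^2=2v^2.
\]
The condition $\sigma$ induces a $\rho$-invariant stability condition on $\cD$, also denoted by $\sigma$. Stable objects of class $g$ in $\cD$ form a smooth symplectic space of dimension $g^2+2$.

Call a stable object $E\in\cC$ \emph{free} if $E\not\simeq\tau E$. The functor $\pi^*$ is an \'etale double cover from the free stable objects onto the $\rho$-fixed stable objects. Every other stable object is $\pi_*G$, with $G$ stable and $G\not\simeq\rho G$; conversely, such a $\pi_*G$ is stable. For these facts and the nonemptiness of $M(v)$, see \cite{PPZ2}.

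\smallskip\noindent\textbf{Input on the K3 cover.}
For a quartic double solid, $\cD$ is the derived category of the branch surface. For a GM threefold we may assume $X$ ordinary by \cite[Theorem~1.6]{KP}. Then $\cD$ is the Kuznetsov component of the GM fourfold branched along $X$.

In both cases the $\rho$-invariant part of the Mukai lattice is $P=\pi^*\ZZ^2=\ZZ\lambda_1\oplus\ZZ\lambda_2$, with $\lambda_i^2=2$ \cite{BP}. We normalize the central charge to be $(\lambda_1+i\lambda_2,-)$. We use the following facts.
\begin{enumerate}[label=\textup{(K\arabic*)}]
\item The kernel of the central charge on the algebraic Mukai lattice is negative definite and contains no class of square $-2$. This also holds for Enriques surfaces.
\item In the GM case, $P^\perp$ contains no algebraic class of square $-4$ and divisibility two.
\item If the algebraic Mukai lattice contains a hyperbolic plane $U$, there is an equivalence $\cD\simeq D^b(S)$, with $S$ a K3 surface, that carries $\sigma$ into $\Stab(S)$.
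\end{enumerate}
For quartics, $\pi_*$ sends skyscraper sheaves to the stable point objects of \cite{APR}, up to an autoequivalence. Thus $\sigma$ is geometric, and (K1) and (K3) follow from \cite{Bridgeland}. For GM varieties, (K1) and (K2) say that periods avoid the divisors of discriminants $2$, $4$ and $8$ \cite{OG,DK1}. For (K3), take a generic deformation of $\sigma$ and the fine moduli space of an isotropic generator of $U$. It is a K3 surface, and its universal family gives the equivalence \cite[Theorems~1.5 and~1.9]{PPZ1}.

For a nonfree stable object $\pi_*G$ of class $u$, put $g=[G]$ and $\kappa=(g,\rho g)$. Then
\begin{equation}\label{eq:kappa}
g^2=u^2-\kappa,\qquad (g-\rho g)^2=2u^2-4\kappa.
\end{equation}
Hence $\kappa\equiv u^2\pmod2$. The class $g-\rho g$ has charge zero, so (K1) gives $\kappa\ge u^2/2$ and excludes $(u^2,\kappa)=(1,1)$. If $u^2>0$, we conclude that $\kappa\ge2$, with equality only if $u^2\in\{2,4\}$. These objects move in dimension $u^2+2-\kappa$.

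\begin{lemma}\label{lem:count}
Suppose $v^2>0$, and suppose that all stable factors of semistable objects of class $v$ have class proportional to $v$. Then $\fM(v)$ is a reduced local complete intersection of pure dimension $v^2$, and the free stable objects are dense. It is normal unless it contains a nonfree stable object with $\kappa=2$. If $v^2\ne4$, the strictly semistable locus has codimension at least two.
\end{lemma}
\begin{proof}
A semistable object has self-extensions only in degrees $0,1,2$. Thus $\fM(v)$ is locally cut out by $\ext^2(E,E)$ equations in a smooth stack of dimension $v^2+\ext^2(E,E)$.

Consider objects with ordered stable factors $E_1,\dots,E_r$ of classes $u_1,\dots,u_r$. Put $\epsilon_{ij}=1$ if $E_i\simeq\tau E_j$, and $\epsilon_{ij}=0$ otherwise. Fix these numbers, and write the dimension of the set of such tuples as $\sum_i(u_i^2+1)-\delta$. Then $\delta\ge0$.

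If $F$ has factors $E_1,\dots,E_{j-1}$, Serre duality gives
\[
\ext^1(E_j,F)-\hom(E_j,F)=(u_j,[F])+\hom(F,\tau E_j)\le\sum_{i<j}\bigl((u_i,u_j)+\epsilon_{ij}\bigr).
\]
The corresponding stratum of $\fM(v)$ therefore has dimension at most $v^2-\Delta$, where
\[
\Delta=\delta+\sum_{i<j}\bigl((u_i,u_j)-\epsilon_{ij}\bigr).
\]
All summands are nonnegative. There are three cases.
\begin{enumerate}
\item Some $\epsilon_{ij}=1$ with $i<j$. Then $E_i$ determines $E_j$, so $\delta\ge u_j^2+1\ge2$.
\item Otherwise, suppose some $\epsilon_{ii}=1$. Then $\delta\ge\kappa-1\ge1$. Thus $\Delta\ge2$ unless $r=1$ and $\kappa=2$.
\item All $\epsilon_{ij}$ vanish. Then $\Ext^2(E,E)=0$, so the stack is smooth along the stratum. If $r\ge2$, then $\Delta\ge1$, with equality only when $r=2$ and $v^2=4$.
\end{enumerate}
The stack has the expected dimension and is consequently a local complete intersection. Serre's criteria give the remaining assertions.
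\end{proof}

\begin{proposition}\label{prop:normal}
For $\cC=\Ku(X)$, the space $M(v)$ is normal if $v$ is not exceptional, and is singular along a divisor otherwise.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:count} applies because the central charge is injective on $\ZZ^2$. If $v^2=\kappa=2$, then $g-\rho g=2g-\pi^*v$ has square $-4$ and divisibility two in $P^\perp$. By (K2), this does not occur on a GM threefold. Normality passes to good moduli spaces.

Let $v=2v_0$ with $v_0^2=1$. The stable objects of class $\pi^*v_0$ form a nonempty fourfold, in which the $\rho$-fixed ones form a surface. Applying $\pi_*$ to the others gives a four-dimensional family of nonfree stable objects in the fivefold $M(v)$. Their tangent spaces have dimension six. If $v^2=2$ on a quartic double solid, use the surface of objects $\pi_*\OO_p$ in the same way. The rotation functor of $\Ku(X)$ permutes the four classes of square two transitively.
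\end{proof}

\begin{corollary}\label{cor:deform}
The number of connected components of $M(v)$ is constant in smooth connected families of threefolds $X$. The same holds for Gieseker moduli with $v^2>0$ and a general polarization in families of Enriques surfaces.
\end{corollary}
\begin{proof}
We may take the base to be a smooth curve. Relative stability conditions and proper relative good moduli spaces exist by \cite[Theorem~21.24 and Section~26]{BLMNPS}. The local equations in Lemma~\ref{lem:count} exist relatively and cut out fibers of the expected dimension. The relative stack is therefore flat with reduced fibers, and so is its good moduli space. Its Stein factorization is \'etale.
\end{proof}

\section{The canonical class and the extension loci}\label{sec:canonical}
This section proves Theorem~\ref{thm:B}(i)--(ii), which do not require connectedness, and prepares the induction.

\begin{proof}[Proof of Theorem~\ref{thm:B}\textup{(i)--(ii)}]
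Let $\cE$ be the universal object. Since $\chi$ is symmetric, stabilizers of polystable objects act trivially on $\det R\Hom(\cE,\cE)$. This line bundle descends to $M(v)$. It is the canonical bundle on the free stable locus, whose complement has codimension at least two.

For a smooth projective curve $C\to\fM(v)$, write
\[
\ch(\cE)=\ch(v)\otimes1+\eta+\ch(v')\otimes[\mathrm{pt}],\qquad \eta\in H^3(X)\otimes H^1(C).
\]
Here $v'$ is the class of the direct image on $X$ of $\cE$, twisted by a line bundle on $C$ of Euler characteristic zero. In particular it is a class of $\Ku(X)$. Riemann--Roch gives
\[
\deg\det R\Hom(\cE,\cE)=\chi(v,v')-\chi(v',v)+\int_{X\times C}\eta^2=\int_{X\times C}\eta^2.
\]
The class $\eta$ represents $\AJ_*:H_1(C)\to H_1(J(X))$. Expanding it in a symplectic basis of $H^3(X,\ZZ)$ gives $\int\eta^2=2\deg\AJ^*\Theta$. This proves (i).

Let $v$ be primitive. At a nonfree object $E=\pi_*G$, the space $M(v)$ is a hypersurface in $\Ext^1(G,G)\oplus\Ext^1(\rho G,G)$, and its quadratic term is the Yoneda square. The two summands are the eigenspaces of $\tau$. The Serre pairing is nondegenerate, alternating on the first summand and symmetric on the second. The quadratic term thus has rank $\kappa\ge3$. A hypersurface singularity with this property is canonical. A general fiber of $\AJ$ then has canonical singularities and numerically trivial canonical class, hence Kodaira dimension zero \cite[Chapter~V]{Nakayama}.
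\end{proof}

\begin{lemma}\label{lem:initial}
If $v^2\in\{1,2\}$, then $M(v)$ is connected.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:deform}, we may take $X$ very general. On a quartic double solid, up to rotation, the two spaces are the connected surface of lines \cite{PY,Welters} and the union of two intersecting threefolds described in \cite{APR}.

On a very general GM threefold, the moduli space of class $\pi^*v$ in $\cD$ is a very general double EPW sextic or double EPW cube; see \cite{PPZ1,KKM}. Its only nontrivial involution is the covering involution. The fixed locus $F$ is connected, is of general type, and has no holomorphic one-forms. For sextics see \cite{DK2}. For cubes this is \cite[Theorems~1.1 and~1.2]{Rizzo}, since a rigid Lagrangian submanifold has no one-forms.

All stable objects of class $v$ are free, since $\pi_*P=2\ZZ^2$. Thus $M(v)\to F$ is an \'etale double cover. If it were trivial, $\AJ$ would be constant on each sheet. Theorem~\ref{thm:B}(i) would give $K_F\equiv0$, a contradiction.
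\end{proof}

For $v^2\ge5$ we define a subset $\Xi(v)\subset M(v)$. If $v=kv_0$, with $v_0$ primitive and $k\ge2$, it is the image of $M(v_0)^k$ under direct sum.

If $v$ is primitive, take its Farey decomposition in the closed octant containing it:
\begin{equation}\label{eq:farey}
v=v_1+v_2,\qquad|\det(v_1,v_2)|=1,\qquad(v_1,v_2)>0.
\end{equation}
Order it so that $v_1$ has the smaller phase. Let $\Xi(v)$ consist of all nonsplit extensions $E_1\to E\to E_2$ with $E_i\in M(v_i)$.

These extensions are stable, as in \cite{LLPZ}. We recall the argument for later use. Rotate the charge so that $v$ has phase one. Then $E_1$ and $E_2[-1]$ have phases in $(0,1)$, and both have the least positive value of $\Im Z$. A nonzero map $E_2[-1]\to E_1$ is therefore injective in the heart, and its cokernel $E$ is semistable of phase one.

\begin{lemma}\label{lem:Xi}
The set $\Xi(v)$ is nonempty and is a union of fibers of $\pi^*$. It is connected if $M(u)$ is connected for all primitive $u$ with $u^2<v^2$.
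\end{lemma}
\begin{proof}
The pullback of a polystable object determines its stable factors up to $\tau$, which gives the statement about fibers. The rest is clear for nonprimitive $v$. For primitive $v$, we have $\Hom(E_2,E_1)=0$ and $\ext^1(E_2,E_1)\ge(v_1,v_2)>0$. The extensions are thus parametrized by a space that is proper over $M(v_1)\times M(v_2)$, with nonempty projective spaces as fibers.
\end{proof}

\section{Nonprimitive classes on an Enriques surface}\label{sec:enriques}
This section proves the irreducibility statement used on the special fiber.

Let $Y$ be an Enriques surface with numerical Grothendieck group $N$. Moduli spaces of class $v$ split according to the two possible determinants $D$ and $D+K_Y$. The rank of $v$ has the parity of $v^2$. For generic $\sigma\in\Stab(Y)$, each $x\in v^\perp$ defines a determinant line bundle $\theta(x)$ on $M_\sigma(v,D)$, up to torsion. We use the following results for generic stability conditions.
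\begin{enumerate}[label=\textup{(E\arabic*)}]
\item If $v^2\ge-1$ and $\pi^*v$ is primitive, then $M_\sigma(v,D)$ is nonempty. It is irreducible if moreover $v^2\ge4$; see \cite[Theorem~0.2]{Yoshioka} and \cite[Section~3]{NY}.
\item If $v^2>0$, the moduli spaces for two generic stability conditions are birational by a map induced by an autoequivalence or an anti-autoequivalence. For very general $Y$, this map is an isomorphism in codimension one \cite[Theorem~1.1]{NY}.
\item If $Y$ is very general, $\pi^*v$ is primitive, and $v^2\ge3$, then $\theta$ identifies $v^\perp$ with $\Pic M_\sigma(v,D)$ modulo torsion \cite[Corollary~1.4]{NY}.
\end{enumerate}

\begin{proposition}\label{prop:enriques}
Let $f_1,f_2,e_1,\dots,e_{10}$ be an orthogonal basis of $N$ with $f_i^2=1$ and $e_i^2=-1$. If $v\in\ZZ f_1\oplus\ZZ f_2$ and $v^2\ge5$, then $\fM_\sigma(v,D)$ is irreducible for generic $\sigma$.
\end{proposition}
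\begin{proof}
By (E1), we may assume $v=kv_0$ with $v_0$ primitive and $k\ge2$. The stack is normal by Lemma~\ref{lem:count}. By (E2), the assertion is independent of $\sigma$. Passing to a Gieseker chamber and applying Corollary~\ref{cor:deform}, we may assume that $Y$ is very general.

\smallskip\noindent\emph{Step 1: even $v_0^2$.}
By \cite[Theorem~1.3]{NY} and (E2), we may take $v$ to be a class of one-dimensional sheaves. Their supports lie in $|D|$, where $D^2=v^2$. This linear system has dimension $D^2/2$, and its general member is smooth and connected. The sheaves on its smooth members form an irreducible stack of dimension $D^2$.

For an integral curve $C$ with $C\cdot K_Y\le0$, the stack of pure sheaves with support cycle $nC$ has dimension at most $(n^2C^2+nC\cdot K_Y)/2$ \cite[Theorem~1.2]{Yuan}. Filter a pure sheaf by the irreducible components of its support. There are no $\Hom$ or $\Ext^2$ groups between the resulting factors. Every fiber of the support map therefore has dimension at most $D^2/2$. By Lemma~\ref{lem:count}, no component lies over the singular members of $|D|$.

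\smallskip\noindent\emph{Step 2: a connected theta locus.}
From now on $v_0^2$ is odd. Let $h$ generate the orthogonal of $v_0$ in $\ZZ f_1\oplus\ZZ f_2$. Write $h^2+1=y_1^2+\dots+y_4^2$ and put $e_0=h+\sum_{i\le4}y_ie_i$. Then $e_0,\dots,e_{10}$ is a basis of $v^\perp$ consisting of classes of square $-1$.

Let $e$ be one of these classes. Choose a very general stability condition with $Z(e)=\varepsilon Z(v_0)$, where $0<\varepsilon\ll1$. Stable objects with the phase of $v$ have classes $xv_0+ye$ of square at least $-2$, so $x\ge0$. A semistable object $\ell$ of class $e$ is consequently stable. Let $\sigma_e$ be a nearby generic condition for which $\ell$ has smaller phase than $v$.

Work in the abelian category of semistable objects of the given phase on the wall. An object of class $v$ is $\sigma_e$-semistable, respectively stable, when its proper nonzero subobjects have $y\ge0$, respectively $y>0$. An object of class $v-e$ is $\sigma_e$-stable when its proper subobjects have $y\ge0$. Hence every nonsplit extension
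\[
0\longrightarrow\ell\longrightarrow E\longrightarrow G\longrightarrow0,\qquad G\in M_{\sigma_e}(v-e),
\]
is semistable, and every stable $E$ with $\Hom(\ell,E)\ne0$ is of this form.

We have $\ext^1(G,\ell)\ge(v-e,e)=1$. By (E1), the extensions of a given determinant are parametrized by a connected proper space $\mathcal P_e$. It surjects onto a moduli space of class $v-e$ with fixed determinant. By normality, its image lies in one irreducible component $W_e$ of the moduli space of class $v$.

On every other component of that determinant, $R\Hom(\ell,E)=0$ for all stable $E$. There $\theta(e)$ is torsion, since the strictly semistable locus has codimension at least two. On the other hand, suppose that $x\perp v,e$ and that $\theta(x)$ is torsion on $W_e$. On $\mathcal P_e$ it is the pullback of the corresponding line bundle for $v-e$, so (E3) gives $x=0$. Thus the kernel of $\theta$ on $W_e$, modulo torsion, has rank at most one.

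\smallskip\noindent\emph{Step 3: comparison of the eleven models.}
Let $\phi_i$ be the isometry of $N$ given by (E2) for $\sigma$ and $\sigma_{e_i}$. We claim that $\phi_i\equiv\id\pmod{2N}$.

Let $\xi$ be the sum of the twelve basis vectors of $N$. The invariant lattice of the K3 cover is $\Lambda^+=\pi^*N+\ZZ\,\pi^*\xi/2$. An autoequivalence of $Y$ lifts to the cover \cite{BrM}. As $Y$ is very general, the lift acts by $\pm1$ on $(\Lambda^+)^\perp$, hence trivially on the discriminant group of $\Lambda^+$. Derived duality is trivial modulo $2N$.

If $x^2$ is even, then $\pi^*x/2\in(\Lambda^+)^\vee$, so $\phi_ix-x\in2N+\ZZ\xi$. Pair this difference with $v_0=\pm\phi_iv_0$. Since $(\xi,v_0)$ is odd, we obtain $\phi_ix-x\in2N$. The even classes and $v_0$ generate $N$, which proves the claim.

The classes $\phi_i^{-1}e_i$ are therefore a rational basis of $v^\perp$. Let $W$ be a component of $M_\sigma(v,D)$. The Bayer--Macr\`i class is nonzero on $W$, so some $\theta(\phi_i^{-1}e_i)$ is not torsion. This property is preserved by isomorphisms in codimension one. Hence $W$ corresponds to $W_{e_i}$, and the kernel of $\theta$ on $W$ has rank at most one. It follows that $W$ corresponds to $W_{e_j}$ for at least ten of the eleven indices $j$. Any two components share an index and so coincide.
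\end{proof}

\section{The ten-nodal K3 surface}\label{sec:nodal}
We construct the special fiber and its Enriques involution.

Put $c=1$ for quartic double solids and $c=3$ for GM threefolds, and let $d=2c^2+2\in\{4,20\}$. Consider the even lattice generated by orthogonal classes $H,C_1,\dots,C_{10}$, with $H^2=d$ and $C_i^2=-2$, together with $(H+\sum C_i)/2$. It has rank eleven, and its discriminant group has nine generators. By \cite{Nikulin1}, it is the Picard lattice of a K3 surface $S_0$. After reflections, $H$ is nef and the $C_i$ are the disjoint smooth rational curves of $H$-degree zero.

Let $N_0$ be the algebraic Mukai lattice of $S_0$. Put $L_i=\OO_{C_i}(-1)$, let $T_i$ be its spherical twist, and set
\begin{gather*}
\lambda_1=(1,0,-1),\qquad\lambda_2=(c,H,c),\qquad s_i=[L_i]=(0,C_i,0),\\
b=(c^2+1,cH,c^2+1).
\end{gather*}
These classes are mutually orthogonal, with $\lambda_j^2=2$, $s_i^2=-2$ and $b^2=-d$. Write $P=\ZZ\lambda_1\oplus\ZZ\lambda_2$ and $R=\bigoplus\ZZ s_i$. Let $\gamma$ be the Hodge isometry of the Mukai lattice equal to $1$ on $P$ and to $-1$ on $P^\perp$. Direct calculation gives the following.
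\begin{enumerate}[label=\textup{(L\arabic*)}]
\item The lattice $P^\perp\cap N_0$ is generated by $b$, the $s_i$, and $(b+\sum s_i)/2$. Its only classes of square $-2$ are the $\pm s_i$.
\item The projection of $N_0$ to $P\otimes\mathbb Q$ is $P+\ZZ(\lambda_1+\lambda_2)/2$. Its nonzero elements have square at least one.
\item The saturation $\Lambda^+$ of $P\oplus R$ is obtained by adjoining $(\lambda_1+\lambda_2+\sum s_i)/2$. It is $2$-elementary, of signature $(2,10)$ and length ten, with integral discriminant form. Hence $\Lambda^+\simeq U\oplus U(2)\oplus E_8(-2)$ by \cite{Nikulin1}.
\end{enumerate}

Write central charges as $Z=(\Omega,-)$. We use Bridgeland's covering $\Stab(S_0)\to\mathcal P_0^+(S_0)$. Its deck group consists of the cohomologically trivial autoequivalences preserving $\Stab(S_0)$ \cite[Theorem~1.1]{Bridgeland}.

Put $\Omega_0=\lambda_1+i\lambda_2$, with charge $Z_0$. Let $B$ be the product of a small $\gamma$-invariant ball around $\Omega_0$ in $(R^\perp\cap N_0)\otimes\CC$ and a small polydisc in $R\otimes\CC$. By (L1),
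\[
B^*:=B\cap\mathcal P_0^+(S_0)=\{\Omega\in B: Z(s_i)\ne0\text{ for all }i\}.
\]
Write the class of a stable object as $p+y$, with $p\in P\otimes\mathbb Q$ and $y\perp P$. Then $-y^2\le p^2+2$. For charges in $B$ this gives
\begin{equation}\label{eq:estimate}
|Z(p+y)-Z_0(p)|\le\varepsilon\sqrt{p^2+2},
\end{equation}
where $\varepsilon\to0$ as $B$ shrinks. Call the object \emph{light} if $p=0$, and \emph{heavy} otherwise. A light stable object has class $\pm s_i$.

\begin{lemma}\label{lem:chamber}
Every charge in $B$ with $\Im\bigl(-Z(s_i)/Z(\OO_x)\bigr)>0$ for all $i$ belongs to a geometric stability condition. These conditions, with a continuous choice of phase, lie in one connected component $\Bt$ of the preimage of $B^*$. Moreover:
\begin{enumerate}
\item the twists $T_i$ preserve $\Bt$, and the group generated by the $T_i^2$ is transitive on the fibers of $\Bt\to B^*$;
\item at every point of $\Bt$, the light stable objects are the shifts of the $L_i$.
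\end{enumerate}
\end{lemma}
\begin{proof}
We have $\Omega_0=(1+ic)\exp(\beta+i\omega)$, with $\omega=H/(c^2+1)$ and $\beta=c\omega$. The stated inequalities say that the perturbed class $\omega$ is ample. By \cite[Sections~6 and~11]{Bridgeland}, it remains to check that $(\exp(\beta+i\omega),\delta)\notin\mathbb R_{\le0}$ for every $(-2)$-class $\delta=(r,l,s)$ with $r>0$.

If this number is real, then $H\cdot l=2cr$, and the number equals
\[
\frac{-2+r^2\omega^2-(l-r\beta)^2}{2r},\qquad\text{where }(l-r\beta)^2\le0.
\]
For $c=3$ we have $10\mid H\cdot l$, so $5\mid r$ and $r^2\omega^2\ge5$. For $c=1$ we have $\omega^2=1$, and $r=1$ forces $(l-\beta)^2\le-5$. The number is positive in all cases.

Consider a general point of the geometric boundary where $Z(s_i)/Z(\OO_x)$ is real. It is of type $(C_{-1})$ or $(C_{-2})$ in \cite[Theorem~12.1]{Bridgeland}, according to the sign of this ratio. By that theorem, $L_i$ is stable there, and $T_i^{\pm1}$ carries boundary points of one type to those of the other. The reflection in $s_i$ preserves $B^*$, so $T_i\Bt=\Bt$. A half-turn of $Z(s_i)$ through the geometric region joins such a point to its image. The full turn therefore acts by $T_i^{\pm2}$. These turns generate $\pi_1(B^*)$, which proves (i).

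If $L_i$ became strictly semistable in $\Bt$, its factors would be light by \eqref{eq:estimate}. At most one of $s_j$ and $-s_j$ lies on a given ray, so their classes could not sum to $s_i$. Thus $L_i$ remains stable. A stable object of square $-2$ is determined by its class up to shift, which proves (ii).
\end{proof}

Call $E\in D^b(S_0)$ \emph{regular} if $R\Hom(L_i,E)=0$ for all $i$. The twists $T_i$ restrict to the identity on the subcategory of regular objects.

\begin{proposition}\label{prop:involution}
Let $\Psi$ be an autoequivalence that preserves $\Bt$ and acts on cohomology by $\gamma$. There are odd integers $n_i$ such that $\iota=\Psi\circ\prod T_i^{n_i}$ has the following properties.
\begin{enumerate}
\item Under an equivalence of $D^b(S_0)$ with the derived category of the K3 cover of an Enriques surface $Y$, it becomes the covering involution.
\item Every point of $\Bt$ with $\Omega\in\Lambda^+\otimes\CC$ is induced from $\Stab(Y)$.
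\item The numerical lattice $N$ of $Y$ satisfies $\pi^*N=P\oplus R$.
\end{enumerate}
The functors $\Psi$ and $\iota$ preserve the regular objects and agree on them.
\end{proposition}
\begin{proof}
The action of $\iota$ on cohomology is $1$ on $\Lambda^+$ and $-1$ on its orthogonal. Let $\Bt^+$ be the locus in (ii). It is connected, because $B^*\cap(\Lambda^+\otimes\CC)\to B^*$ is a homotopy equivalence. By Lemma~\ref{lem:chamber}(i), we can choose the $n_i$ so that $\iota$ fixes one point of $\Bt^+$. It then fixes all of them. In particular $\iota L_i\simeq L_i$, which gives the last assertion.

Let $u,u'$ be isotropic generators of a summand $U\subset\Lambda^+$, with $(u,u')=-1$. The class $u$ is primitive in $(\Lambda^+)^\vee$, so a general point of $\Bt^+$ lies on no wall for $u$. Its moduli space is a K3 surface $S'$. A universal family gives $D^b(S')\simeq D^b(S_0)$ \cite{BM}, and we can normalize it so that $u=[\OO_x]$ and $u'=(1,0,0)$.

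The functor $\iota$ permutes the skyscraper sheaves of $S'$ and fixes $(1,0,0)$. It is therefore induced by an automorphism of $S'$. This is an antisymplectic involution with invariant lattice $U(2)\oplus E_8(-2)$, so it has no fixed points \cite{Nikulin2}. This proves (i). The connected set $\Bt^+$ consists of invariant stability conditions and contains one that is geometric on $S'$. This gives (ii); see \cite[Section~3]{NY}.

Finally, $\pi^*N$ is the index-two sublattice of $\Lambda^+$ where the first and last Mukai coordinates have the same parity. It contains all vectors of square $\pm2$. Hence it contains $P\oplus R$, which also has index two.
\end{proof}

\section{The relative family}\label{sec:family}
This section connects $S_0$ to the K3 cover of a smooth threefold.

Let $a=\sum a_is_i$ with $a_i\in\ZZ_{>0}$. Put $\Omega_\zeta=\Omega_0+\zeta a$, for $\zeta$ in a small disc. Then $\gamma\Omega_\zeta=\Omega_{-\zeta}$, and $\Omega_\zeta\in B^*\cap(\Lambda^+\otimes\CC)$ for $\zeta\ne0$.

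\begin{proposition}\label{prop:family}
For a suitable $a$, there exist a smooth projective family $\cS\to T$ over a smooth pointed curve with special fiber $S_0$, a $T$-linear autoequivalence $\Phi$ of $D^b(\cS)$, and stability conditions $\sigma_\zeta$ over $T$ with charges $\Omega_\zeta$, indexed by the universal cover of the punctured disc, with the following properties.
\begin{enumerate}
\item We have $\sigma_{\zeta,0}\in\Bt$, and Proposition~\ref{prop:involution} applies to $\Psi=\Phi_0$.
\item For $t\ne0$, the conditions $\sigma_{\zeta,t}$ extend across $\zeta=0$, and $\Phi_t$ is an involution fixing $\sigma_{0,t}$.
\item For very general $t$, there are a smooth threefold $X_t$ in the given family and an equivalence of its K3 cover with $D^b(S_t)$ carrying $(P,\sigma,\rho)$ to $(P,\sigma_{0,t},\Phi_t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the surfaces.}
The class $nH-\sum a_iC_i$ is ample for $n\gg0$. Take a general curve $T$ through $S_0$ in the family of deformations on which $H$ and $\sum a_iC_i$ remain algebraic. Its very general fiber has Picard rank two. By (L1), that fiber has no algebraic $(-2)$-class in $P^\perp$. After removing finitely many points, the same holds for all $t\ne0$. We freely replace $T$ by \'etale neighborhoods of $0$.

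For $c=1$, the Picard lattice of $S_0$ has no isotropic class of $H$-degree one or two. Thus $H$ embeds the very general $S_t$ as a smooth quartic. Let $X_t$ be the double solid branched along it. Its invariant lattice is our $P$ after a twist by a power of $\OO(H)$ \cite{BP}.

For $c=3$, the periods of $P^\perp$ lie in the irreducible divisor of discriminant $20$ in the period space of GM fourfolds. The image of the period map is open and meets this divisor \cite{OG,DK1}, \cite[Theorem~8.1]{DIM}. The choices $a=s_1+m\sum s_i$, with $m\ge1$, give infinitely many hypersurfaces in that divisor. Choose one that meets the image. Periods depend only on the Lagrangian data, so they are also realized by fourfolds branched along ordinary GM threefolds \cite{DK1}. This gives $X_t$.

In both cases we obtain a Hodge isometry of Mukai lattices identifying the two copies of $P$. After composing with the reflection in $\lambda_1$ if necessary, and rotating the charge, it identifies the central charges.

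\smallskip\noindent\emph{Step 2: the stability conditions.}
By Lemma~\ref{lem:chamber}, some $\Omega_{\zeta_0}$ is geometric on $S_0$. Up to $\mathrm{GL}_2^+(\mathbb R)$, it equals $\exp(\beta'+i\omega')$, where $\beta'$ and $\omega'$ are defined on all fibers. Join it to large volume by scaling $\omega'$. After shrinking $T$, no $(-2)$-class of any fiber has charge zero on this path. For a small disc, the same holds for all $\Omega_\zeta$ with $\zeta\ne0$. Indeed, \eqref{eq:estimate} holds for these charges uniformly in $t$, by the Cauchy--Schwarz inequality.

At large volume, tilt stability is a stability condition over $T$. The deformation theorem \cite[Theorem~22.2]{BLMNPS} continues it along the path and around the punctured disc. As in \cite[Section~8]{Bridgeland}, the required support property follows from the bound $g^2\ge-2$ for stable classes. This defines $\sigma_\zeta$, with $\sigma_{\zeta,0}\in\Bt$.

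By openness, we may assume that $\sigma_{\zeta_0}$ is geometric on every fiber. For $t\ne0$, the whole disc lies in $\mathcal P_0^+(S_t)$, so $\sigma_{\zeta,t}$ is single-valued and extends to $\zeta=0$.

\smallskip\noindent\emph{Step 3: the autoequivalence.}
Let $\sigma_{-\zeta_0}$ be obtained from $\sigma_{\zeta_0}$ by a half-turn. Every orientation-preserving Hodge isometry is induced by an equivalence respecting the distinguished components \cite{Hartmann}. Composing with a deck transformation gives an autoequivalence $\Psi$ of $D^b(S_0)$ that acts by $\gamma$ and satisfies $\Psi\sigma_{\zeta_0,0}=\sigma_{-\zeta_0,0}$. In particular it preserves $\Bt$.

Near $0$, the relative moduli space $\cS'\to T$ of $\sigma_{-\zeta_0}$-stable objects of class $\gamma(0,0,1)$ is a smooth proper family of K3 surfaces. The functor $\Psi$ identifies its special fiber with $S_0$. The class $\gamma(1,0,0)$ is algebraic on all fibers. Hence there is a universal family, and we can normalize it to send $(1,0,0)$ to this class. It defines an equivalence $D^b(\cS')\simeq D^b(\cS)$ extending $\Psi$.

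Since $\gamma$ is a Hodge isometry on every fiber, $\cS'$ and $\cS$ have the same marked period map. By local Torelli, they are isomorphic over an \'etale neighborhood of $0$. We obtain $\Phi$, with $\Phi_0=\Psi$.

The condition $\Phi_t^{-1}\sigma_{-\zeta_0,t}$ is geometric, with the same charge and point phase as $\sigma_{\zeta_0,t}$. The two therefore agree. For $t\ne0$, continuation gives $\Phi_t\sigma_{\zeta,t}=\sigma_{-\zeta,t}$ on the whole disc. Thus $\Phi_t$ fixes $\sigma_{0,t}$. The deck transformation $\Phi_t^2$ has a fixed point and is the identity.

By (K3) and \cite{Hartmann}, the isometry of Step~1 is induced by an equivalence carrying $\sigma$ into $\Stab(S_t)$. After a deck transformation it carries $\sigma$ to $\sigma_{0,t}$. Then $\Phi_t^{-1}\rho$ is also a deck transformation with a fixed point, so $\rho\simeq\Phi_t$.
\end{proof}

\section{Specialization of the components}\label{sec:limit}
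We use this family to prove that every component of $M(v)$ meets $\Xi(v)$.

For $0\ne w\in P$, let $\sigma^w=\sigma_\zeta$, where $\zeta$ is a small positive multiple of $Z_0(w)$. The function $\Im(Z/Z_0(w))$ is constant along the segment from $0$ to $\zeta$. For $t\ne0$, the conditions $\sigma^w_t$ and $\sigma_{0,t}$ therefore have the same semistable and stable objects with the phase of $w$.

On $S_0$, a shift of each $L_i$ has this phase. By \eqref{eq:estimate}, a heavy stable object of this phase has projection $p\in\mathbb Q_{>0}w$. A stable object whose class is a multiple of $w$ is regular: it has no maps to or from these shifts, and its Euler pairing with them is zero.

Let $\cM\to T$ be the proper relative good moduli space of $\sigma^w$-semistable objects of class $w$. Simple objects with class in $P$ and no negative self-extensions form an algebraic space that is smooth over $T$ \cite[Theorem~1.4]{Perry}. Remove the nonregular objects from its special fiber. Then $\Phi$ acts as an involution, so its fixed locus is smooth over $T$.

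Let $\cF$ be the open part of this fixed locus consisting of $\sigma^w$-semistable objects of class $w$. It has relative dimension
\[
n=\tfrac12w^2+1.
\]
After a finite base change, and after shrinking $T$ around $0$, each connected component of $\cF$ has irreducible fibers over $T\setminus\{0\}$. Stable objects are dense in its very general fiber by Lemma~\ref{lem:count}.

\begin{lemma}\label{lem:limit}
Let $F$ be a component of $\cF$, and let $\overline F$ be the closure of its image in $\cM$. The general point of every irreducible component of $\overline F_0$ is a stable object belonging to $F_0$.
\end{lemma}
\begin{proof}
The fiber $\overline F_0$ is nonempty and of pure dimension $n$. Let $W$ be a component. The good moduli map is closed, so we can cover $\overline F$ by an atlas of the closure of $F$ in the stack. Normalize after a finite base change and pass to an open subset. We obtain a smooth morphism $V\to T$ and a semistable family $\cE$ over $V$, whose general members lie in $F$ and for which $V_0$ dominates $W$.

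The trace of the product of two Kodaira--Spencer classes defines a regular relative two-form $\omega_{\cE}$ on $V$ \cite{KM}. It is additive in exact triangles of families. For a family of stable objects it is the pullback of the symplectic form. It vanishes on a general fiber, since $\Phi_t$ is antisymplectic. Hence it vanishes on $V_0$.

After a generically finite cover of $V_0$, the family has a relative Jordan--H\"older filtration. Let $g_j=p_j+y_j$, for $1\le j\le r$, be the classes of its heavy factors. The light factors are rigid. By additivity, the image of this cover in the product of the stable moduli spaces of the $g_j$ is isotropic. The factors determine the point of $W$, so
\begin{equation}\label{eq:isotropic}
w^2+2=2n\le\sum_{j=1}^r(g_j^2+2)\le\sum_{j=1}^r(p_j^2+2).
\end{equation}
The $p_j$ are positive multiples of $w$ with sum $w$. Thus \eqref{eq:isotropic} gives $\sum_{i<j}(p_i,p_j)\le r-1$, and each term is at least one by (L2).

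If $r\ge2$, this forces $r=2$, $p_1^2=p_2^2=1$, and equality throughout \eqref{eq:isotropic}. Then $g_1^2=1$, which is impossible in an even lattice. Hence $r=1$, and \eqref{eq:isotropic} gives $g_1=w$. The light factors have total charge zero and lie on one ray, so there are none.

The general object $E$ of $W$ is thus stable, hence regular. So is $\Phi_0E=\iota E$. The relative stable locus is separated, and $E$ is a limit of fixed objects. Therefore $E\simeq\Phi_0E$, and $E\in F_0$.
\end{proof}

By Proposition~\ref{prop:involution}, the classes $\lambda_j$ and $s_i$ are the pullbacks of an orthogonal basis of $N$ as in Proposition~\ref{prop:enriques}. We use the same letter $v$ for the class on $Y$ and the class in $\Ku(X_t)$ that pull back to $w$.

\begin{lemma}\label{lem:existence}
Let $w=\pi^*v$ be primitive. For either determinant there are infinitely many objects of class $v$ on $Y$ whose pullback is $\sigma^w_0$-stable. If $v^2$ is odd, these pullbacks are $\sigma_{\zeta,0}$-stable for all sufficiently small $\zeta\ne0$.
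\end{lemma}
\begin{proof}
By (E1), the semistable stack for a nearby generic condition is nonempty for both determinants. By Lemma~\ref{lem:count}, it has dimension $v^2$ and its general object is free. It suffices to show that the strictly $\sigma^w_0$-semistable objects form a stack of smaller dimension.

The light stable objects on $Y$ with the phase of $v$ are the two descents $\ell_i$ and $\tau\ell_i$ of the appropriate shift of $L_i$. There are no extensions among them. Since $v$ is primitive, a semistable object of class $v$ has exactly one heavy factor $G$, of class $v-\sum j_i[\ell_i]$ with $j_i\ge0$. It therefore has a three-step filtration whose middle factor is $G$ and whose outer factors are direct sums of light objects.

The group $\Ext^1$ between $G$ and $\ell_i$ or $\tau\ell_i$, in either order, has dimension $j_i$. The outer factors have automorphism groups of total dimension at least $\sum j_i$. Put $\epsilon=1$ if $G$ is not free, and $\epsilon=0$ otherwise. The stratum has dimension at most
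\[
\Bigl(v^2-\sum j_i^2+\epsilon\Bigr)+\sum j_i^2-\sum j_i=v^2+\epsilon-\sum j_i.
\]
If $\epsilon=1$, then $G$ has even rank, so $[G]^2$ is even. A summand of $\pi^*G$ has projection $w/2$, so $v^2$ is even by (L2). Hence $\sum j_i$ is even. In both cases the bound is less than $v^2$ whenever $\sum j_i>0$.

Now let $v^2$ be odd. Suppose that one of the stable pullbacks becomes strictly semistable as $\zeta$ varies. By \eqref{eq:estimate}, the projections of its factors lie in a fixed finite set. For a small disc, each projection is then zero or a positive multiple of $w$. By (L2), exactly one factor is heavy. The first or last factor is consequently a shift of some $L_i$, contrary to regularity.
\end{proof}

\begin{lemma}\label{lem:extensions}
Let $\cE_1,\cE_2$ be $\Phi$-invariant families of simple objects over $T$, with classes $\pi^*v_1,\pi^*v_2\in P$ and $(v_1,v_2)>0$. Suppose that their special members $\pi^*E_1,\pi^*E_2$ are regular, lie in a common heart, and satisfy $\Hom(\pi^*E_2,\pi^*E_1)=0$. Near $0$ there is a $\Phi$-invariant extension of $\cE_2$ by $\cE_1$ whose special member is the pullback of a nonsplit extension of $E_2$ by $E_1$. Its very general member is the pullback of a nonsplit extension in $\Ku(X_t)$.
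\end{lemma}
\begin{proof}
Near $0$, the relative Hom complex is a map of vector bundles in degrees one and two. Its kernel $\mathcal V$ is a subbundle, since $T$ is a smooth curve. Thus $\mathcal V_0\subset\Ext^1(\pi^*E_2,\pi^*E_1)$.

Isomorphisms $\Phi\cE_i\simeq\cE_i$ induce an automorphism of $\mathcal V$. For very general $t$, write $\cE_{i,t}=\pi^*E_{i,t}$. The automorphism is then a multiple of the involution with eigenspaces
\[
\Ext^1(E_{2,t},E_{1,t})\qquad\text{and}\qquad\Ext^1(E_{2,t},\tau E_{1,t}).
\]
Both have dimension at least $(v_1,v_2)$. After rescaling, we obtain an involution of $\mathcal V$ with two nonzero eigenbundles.

On the special fiber it is, up to sign, the involution defined by $\iota$. One eigenbundle therefore specializes into $\Ext^1_Y(E_2,E_1)$. Take a section of it that does not vanish at $0$.
\end{proof}

\begin{proposition}\label{prop:meets}
Let $v^2\ge5$. For very general $t$, every irreducible component of $M(v)$ on $X_t$ meets $\Xi(v)$.
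\end{proposition}
\begin{proof}
Put $w=\pi^*v$. The images under $\pi^*$ of the components of $M(v)$ are the fibers $\overline F_t$. By Lemma~\ref{lem:Xi}, we must show that each $\overline F_t$ meets $\pi^*\Xi(v)$.

Choose a generic stability condition $\sigma'$ on $Y$ close to $\sigma^w_0$. For each determinant $D$, let $U_D\subset\cF_0$ consist of the simple regular pullbacks of objects of $\fM_{\sigma'}(v,D)$. By Proposition~\ref{prop:enriques}, $U_D$ is irreducible or empty. Every stable object of $\cF_0$ lies in some $U_D$. Lemma~\ref{lem:limit} now shows that
\begin{equation}\label{eq:contains}
\text{every component of $\cF$ contains a nonempty $U_D$.}
\end{equation}

\smallskip\noindent\emph{Case 1: $v^2$ is odd.}
Tensoring by $K_Y$ exchanges the determinants, so $U_D=U_{D+K_Y}$. By \eqref{eq:contains}, $\cF$ has one component, and the assertion follows.

\smallskip\noindent\emph{Case 2: $v=kv_0$, with $v_0$ primitive and $k\ge2$.}
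Fix $D$. By Lemma~\ref{lem:existence}, there are objects $E_1,\dots,E_k$ of class $v_0$ on $Y$, of total determinant $D$, with stable and pairwise nonisomorphic pullbacks. The fixed locus is smooth, so these pullbacks extend to invariant stable families over $T$.

Apply Lemma~\ref{lem:extensions} successively. A nonsplit extension of two simple objects with no maps between them is simple, so the hypotheses hold at each stage. We obtain a section of $\cF$ through a point of $U_D$. Its very general member is S-equivalent to a point of $\pi^*\Xi(v)$. Since $D$ was arbitrary, \eqref{eq:contains} proves the assertion.

\smallskip\noindent\emph{Case 3: $v$ is primitive and $v^2$ is even.}
Both classes in \eqref{eq:farey} have odd square. Fix $D$, and choose $E_1,E_2$ of these classes by Lemma~\ref{lem:existence}, with total determinant $D$. Their pullbacks are regular and $\sigma^w_0$-stable. They extend to invariant families whose general members are $\sigma_{0,t}$-stable.

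Lemma~\ref{lem:extensions} gives a family with very general member in $\pi^*\Xi(v)$ and special member $\pi^*E$, where $E$ is a nonsplit extension of $E_2$ by $E_1$. The argument following \eqref{eq:farey} shows that $E$ is $\sigma^w_0$-semistable on $Y$. It has one heavy factor and its pullback is regular, so it is stable.

The resulting section of $\cM$ lies in some $\overline F$. By Lemma~\ref{lem:limit}, the point $[\pi^*E]$ lies in the closure of a set $U_{D'}\subset F$. By properness, it is represented by $\pi^*E'$ for a semistable object $E'$ of determinant $D'$. As $E$ is stable, $E'$ is $E$ or $E\otimes K_Y$. The rank is even, so $D'=D$.

Thus $\overline F_t$ meets $\pi^*\Xi(v)$ for the component $F$ containing $U_D$. Again \eqref{eq:contains} completes the proof.
\end{proof}

\section{Irreducibility and its consequences}\label{sec:proofs}
We now complete the proofs of the main results.

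\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:count} and Proposition~\ref{prop:normal}, it remains to prove that $M(v)$ is connected when $v^2\ne4$. We argue by induction on $v^2$, for all $X$ at once. Lemma~\ref{lem:initial} treats $v^2\le2$, and no class has square three.

Let $v^2\ge5$. No primitive class has square four, so $\Xi(v)$ is connected by induction and Lemma~\ref{lem:Xi}. On the threefold $X_t$ of Proposition~\ref{prop:meets}, every component of $M(v)$ meets this set. Thus $M(v)$ is connected on $X_t$, for every class of the given square. Corollary~\ref{cor:deform} extends the conclusion to all $X$ in the family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}\textup{(iii)}]
The abelian variety $J(X)$ is simple \cite{DK2}. A sum of irreducible subvarieties of dimensions $d_1$ and $d_2$ therefore has dimension $\min(10,d_1+d_2)$. For $v^2=1,2$, the proof of Lemma~\ref{lem:initial} shows that $M(v)$ is of general type. By Theorem~\ref{thm:B}(i), its image has dimension two or three, respectively.

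Choose coordinates with $v=(x,y)$ and $x\ge y\ge0$. The image of $\Xi(v)$ is a translate of $\AJ(M(v_1))+\AJ(M(v_2))$. Induction along \eqref{eq:farey} gives
\[
\dim\AJ(M(v))\ge\min(10,2x+y).
\]
Every primitive class with $2x+y\le9$ has square at most $17$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $F(1)$ be Ulrich of rank $r$. Then $F$ and $F(-1)$ are acyclic, so $F\in\Ku(X)$. Its Hilbert polynomial gives $[F]=r[I_l]$, where $l$ is a line. This class has square $r^2\ge9$.

Ulrich bundles are Gieseker-semistable, so $F$ is tilt-semistable for $\beta<0$ outside a largest semicircular wall. In particular this holds when $0<\alpha<-\beta\ll1$. In this region the rotated tilt stability induces a Serre-invariant condition on $\Ku(X)$ \cite{PY}. There $F[1]$ lies in the rotated heart. It is semistable, because $F$ is tilt-semistable and $\Hom(\OO_x,F[1])=0$ for every point $x$.

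Local freeness and the Ulrich vanishings are open conditions. The Ulrich bundles thus form an open substack of $\fM(r[I_l])$. This stack is normal by Lemma~\ref{lem:count} and irreducible by Theorem~\ref{thm:A}.
\end{proof}

\section{Remaining questions}\label{sec:remaining}
For the four classes of square four we have proved that $M(v)$ is not normal, but we have not counted its components. We have also not determined whether the fibers in Theorem~\ref{thm:B} are connected, or whether they are simply connected Calabi--Yau varieties.

\end{document}
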